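\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop-defi}[thm]{Proposition-Definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\spl}{\mathrm{sp}}
\newcommand{\la}{\langle}
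\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\tr}{tr}

\title[Genus Two Gopakumar-Vafa Invariants]{Multiple Covers and Genus Two Gopakumar-Vafa Invariants of Hyperk\"ahler Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the contribution of multiple covers to genus two curve counting on holomorphic symplectic fourfolds. For a curve class of any divisibility, we prove that an explicit M\"obius sum of reduced Gromov-Witten invariants equals a reduced Donaldson-Thomas invariant of one-dimensional sheaves. This defines integer genus two Gopakumar-Vafa invariants in imprimitive classes. In primitive classes it proves the genus two integrality and sheaf counting conjectures of Cao-Oberdieck-Toda.
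\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a holomorphic symplectic fourfold, that is, a smooth projective fourfold with a non-degenerate holomorphic $2$-form $\sigma$. The form gives surjective cosections on the moduli spaces of curves in $X$, and the ordinary curve counts are zero. For stable maps this follows from the work of Kiem-Li \cite{KL}. For the sheaf-theoretic virtual classes of Borisov-Joyce \cite{BJ} and Oh-Thomas \cite{OT1} it was proved by Savvas \cite{Sav} and Kiem-Park \cite{KiP}. Removing the trivial part of the obstruction theory gives two reduced theories, and one wants to know how they are related.

The reduced class of $\overline M_g(X,\beta)$ has dimension $2-g$. Genus zero and genus one have counterparts on any Calabi-Yau fourfold \cite{KP,CMT}. Genus two, where one expects finitely many curves, has none. Cao-Oberdieck-Toda \cite{COT} defined a genus two Gopakumar-Vafa invariant for \emph{primitive} $\beta$ through a heuristic calculation in an ideal geometry. They conjectured that it is an integer and that it equals an integral over a moduli space of sheaves, and they checked this for products of K3 surfaces and for $T^*\bP^2$. Apart from special cases, they left imprimitive classes open. There one has to account for genus two covers of moving families of rational and elliptic curves, which is difficult even in an ideal geometry.

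In this paper we find and prove the formula for all classes. We use the generic transversality method that Pardon \cite{Par} introduced for threefolds. Karpov-Thimm \cite{KT} have recently carried it over to Calabi-Yau fourfolds, on foundations due to Karpov \cite{Kar1,Kar2}, in order to compare Gromov-Witten and stable pair invariants with primary insertions. Those invariants vanish on $X$. The classes we have to compare lie two dimensions below the top dimension of the space of curves, so they are not determined by their multiplicities at generic curves.

\subsection*{Statement of results}
Write $\la\cdots\ra_{g,\beta}$ for reduced Gromov-Witten invariants, $c_2=c_2(X)$, and $\la\Delta\ra_{0,\beta}$ for the two-point invariant with the diagonal of $X\times X$ inserted. Let $\mu$ be the M\"obius function. Define
\begin{equation}\label{main formula}
\begin{split}
n_{2,\beta}=\sum_{k\gamma=\beta}\mu(k)\Big(&k^3\la\,\ra_{2,\gamma}+\frac{k}{24}\la\tau_0(c_2)\ra_{1,\gamma}+\frac{1}{1152k}\la\tau_0(c_2)\tau_0(c_2)\ra_{0,\gamma}\\
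&-\frac{1}{48k}\la\Delta\ra_{0,\gamma}+\frac{1}{48k^3}\la\tau_1(c_2)\ra_{0,\gamma}+\frac{1}{48k^5}\la\tau_3(1)\ra_{0,\gamma}\Big).
\end{split}
\end{equation}
For primitive $\beta$ only $k=1$ occurs, and this is the invariant of \cite{COT}. Let $M_\beta$ be the moduli space of one-dimensional stable sheaves $F$ with $[F]=\beta$ and $\chi(F)=1$. Let $\bF$ be a universal sheaf and $\pi\colon X\times M_\beta\to M_\beta$ the projection.

\begin{thm*}[Theorem~\ref{main theorem}]
For every holomorphic symplectic fourfold $X$ and every effective curve class $\beta$,
$$n_{2,\beta}=\int_{[M_\beta]^{\red}}c_2(R\pi_*\bF),$$
where $M_\beta$ has its canonical orientation. In particular, $n_{2,\beta}$ is an integer.
\end{thm*}

The powers of $k$ in \eqref{main formula} are those that occur in Oberdieck's multiple cover conjecture for varieties of $K3^{[n]}$ type \cite{Ob}. We do not use that conjecture, and we make no assumption on the deformation type of $X$. The coefficient $\mu(k)k^3$ comes from the Euler characteristic of the moduli space of rank $k$ Higgs bundles on a genus two curve. We do not treat the stable pair invariants of \cite{COT2}, which would require a wall-crossing formula in addition.

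The main step holds for Calabi-Yau fourfolds with no symplectic form.

\begin{thm*}[Theorem~\ref{universal formula}]
For families of Calabi-Yau fourfolds as in Setup~\ref{counting problem}, the invariant defined by $c_2(R\pi_*\bF)$ is a universal linear combination of Gromov-Witten invariants of genus at most two.
\end{thm*}

On a holomorphic symplectic fourfold only six sequences of the universal coefficients matter. We find them from local examples.

\subsection*{Layout of the paper}
In \S2 we set up the virtual classes in analytic families. In \S3 we perturb a family to a generic one and connect curves of the same type by deformations. The universal formula is proved in \S4. The local examples are computed in \S5, and the main theorem is deduced in \S6.

\subsection*{Notation and conventions}
Analytic spaces are Hausdorff and second countable. $H_*$ is Borel-Moore homology, with rational coefficients unless stated otherwise. A closed analytic subset and its fundamental class are identified when convenient. We write $\sigma_j(n)=\sum_{k|n}k^j$.

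\section{Background on Families of Fourfolds and Virtual Classes}

\subsection{Families and cycles}
A \emph{family} is a holomorphic submersion $\xX\to B$ of relative dimension four, not necessarily proper, with a relative holomorphic volume form $\Omega$. Unless stated otherwise, $B$ is a complex manifold of dimension $b$. We write $T$ for the relative tangent bundle and $c_i=c_i(T)$.

The non-zero compact effective one-cycles with connected support in the fibers form an analytic space \cite{BM}. The letter $Z$ denotes an open subset of it, and all moduli spaces are taken over $Z$. For $z=\sum_{i=1}^r m_iC_i$, with $C_i$ of geometric genus $g_i$, put
$$\|z\|=\sum m_i,\qquad \iota(z)=\Big(\|z\|,\,-r,\,-\sum g_i\Big).$$
We call $\iota(z)$ the \emph{index} and order indices lexicographically. In a limit $\|z\|$ cannot decrease. If it is unchanged then $r$ cannot increase, and if $r$ is also unchanged then no $g_i$ can increase. Hence the sets $Z_{\geq\iota}$ are closed.

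\subsection{Stable maps}

\begin{defi}
A \emph{diagram} $\Gamma$ is a connected graph with a genus $g_v$ and an integer weight $k_v\geq1$ at each vertex, together with markings and insertions, taken from the following list.
\begin{enumerate}
\item One vertex of weight $k$. There are seven diagrams $\Gamma_1(k),\dots,\Gamma_7(k)$, given in order by
\begin{gather*}
\la\,\ra_2,\quad \la\tau_0(c_2)\ra_1,\quad \la\tau_0(c_2)\tau_0(c_2)\ra_0,\quad \la\Delta\ra_0,\\
\la\tau_1(c_2)\ra_0,\quad \la\tau_3(1)\ra_0,\quad \la\tau_0(c_3)\ra_0.
\end{gather*}
Here $\Delta$ stands for a loop.
\item Two genus zero vertices joined by an edge, with either $\psi$ at one end of the edge or one marking carrying $c_2$.
\item A genus one vertex joined to a genus zero vertex, or a chain of three genus zero vertices, with no insertion.
\end{enumerate}
\end{defi}

Let $M_\Gamma$ parameterize tuples of non-constant stable maps $f_v\colon C_v\to\xX$ into one fiber which agree along the edges. They glue to a map $f\colon C'\to\xX$. If $\fM_\Gamma$ is the stack of domains, then $R\Gamma(C',f^*T)$ gives a perfect obstruction theory relative to $\fM_\Gamma\times B$ \cite{BF}. The virtual class is defined over any analytic base as a relative (bivariant) Borel-Moore class, and it commutes with base change; see \cite{Par}. We cap it with the insertions and push forward by the proper map $(f_v)\mapsto\sum k_vf_{v*}[C_v]$ to obtain
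$$G_\Gamma\in H_{2b-2}(Z).$$
This map lands in $Z_{\geq\iota(\Gamma)}$, where $\iota(\Gamma)=(\sum k_v,-\#\{v\},-\sum g_v)$. We also regard $G_\Gamma$ as a class on that closed subset.

\subsection{Stable sheaves}
A compactly supported pure one-dimensional sheaf $F$ with $\chi(F)=1$ is \emph{stable} if all its non-zero quotients have $\chi>0$. This is Gieseker stability for any polarization. Stable sheaves on the fibers of $\xX$ form a fine moduli space $M$, with local structure given by \cite{ST}, and there is a cycle map $p\colon M\to Z$.

The Atiyah class \cite{BuF} gives an obstruction theory $\bE$ for $M\to B$ whose dual has cohomology $\Ext^i(F,F)$, $i=1,2,3$. Serre duality makes it symmetric, with quadratic form $q$ on $\Ext^2(F,F)$. We orient it by the following extension of the work of Joyce-Upmeier \cite{JU}.

\begin{thm}\emph{\cite[Theorem~1.1(b) and the proof of Theorem~1.3]{Kar1}}\label{orientations}
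A compact curve in an analytic Calabi-Yau fourfold has arbitrarily small neighbourhoods on which compactly supported perfect complexes with $c_1=c_2=0$ have a canonical orientation. These orientations are compatible with open embeddings and with families.
\end{thm}

We fix the overall sign as follows. For the zero section $C$ of $\oO\oplus\oO(-1)^2$ over $\bP^1$ we have $\Ext^2(\oO_C,\oO_C)=0$, and we require the virtual class at $\oO_C$ to be the fundamental class.

\begin{prop-defi}\label{DT class}
Suppose that one of the following holds.
\begin{enumerate}
\item $M$ is a quasi-projective scheme and its obstruction theory is algebraic.
\item $Z$ is Stein, and $\xX$ has a line bundle of positive degree on every component of every cycle in $Z$.
\end{enumerate}
Then, over relatively compact open subsets of $Z$, there is a class $[M]^\vir\in H_{2b+2}(M,\bZ)$ which commutes with base change between complex manifolds.
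\end{prop-defi}

\begin{proof}
We check the two inputs to the construction of \cite{OT1}. The first is a symmetric resolution $E_0\to E\to E_0^\vee$ of $\bE^\vee$. It exists, and any two can be compared, when $M$ has enough vector bundles. This is clear in case (1). In case (2), work over a relatively compact Stein open subset of $Z$. All our sheaves are modules over a fixed infinitesimal neighbourhood of the supports, which is projective over this subset. By \cite{Sim}, $p$ is proper and a determinant line bundle is ample on its fibers. Relative Serre vanishing and Cartan's theorems then show that every coherent sheaf on $M$ is globally generated after a twist.

The second input is that the cone $\mathsf C\subset E$ obtained from the relative intrinsic normal cone is isotropic as a set. This is a semiregularity argument, as in \cite{BKP,Kar2}. A point of $\mathsf C$ represents the obstruction $\ob\in\Ext^2(F,F)$ to extending a family $F_n$ from $\bC[t]/t^n$ to $\bC[t]/t^{n+1}$, along an arc in $B$ \cite[\S4]{BF}. Pull $\xX$ back to the arc, put $I=(t^n)$, and let $C$ be the support of $F$. The completed derived de Rham complex of the subspace defined by $I$ is the $I$-adic completion $\widehat\Omega^\bullet$, and the second step of its Hodge filtration is
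$$\mathrm{Fil}^2=[I^2\to I\widehat\Omega^1\to\widehat\Omega^2\to\cdots]$$
\cite{Bha}. Consider $\ch_2(F_n)\in H^4_C(\mathrm{Fil}^2)$. The $I/I^2$-component of the Atiyah class is the obstruction class. Hence the image of $\ch_2(F_n)$ in $H^4_C(I^2/I^3)$ integrates against $\Omega$ to
$$\pm\tfrac12q(\ob)\,t^{2n}+O(t^{2n+1})\in\bC[t]/t^{3n}.$$
This integral depends only on the image of $\ch_2(F_n)$ in $H^4_C(\oO/I^3)$. That image factors through $H^4_C(\widehat\Omega^\bullet)=H_4(C,\bC)=0$. So $q(\ob)=0$.

Now write $E=E^+\oplus iE^+$, with $q$ positive definite on the oriented real bundle $E^+$. A non-zero isotropic vector has non-zero projection to $E^+$. The Thom class of $E^+$ therefore pulls back to a class on $(\mathsf C,\mathsf C\setminus M)$, and $[M]^\vir$ is its cap product with $[\mathsf C]$. By \cite{OT2}, this is the topological form of the Oh-Thomas class. Independence of the resolution is proved as in \cite{OT1}. Base change holds because Gysin maps take the class of the relative normal cone to the class of the relative normal cone and commute with cap products (cf. \cite{Park}).
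\end{proof}

\begin{setup}\label{counting problem}
A \emph{counting problem} $\eta$ consists of a family $\xX\to B$, an open set of cycles $Z$ and a class $a\in H^*_c(Z)$, such that:
\begin{enumerate}
\item $Z$ is a locally closed subvariety of the Chow variety of a quasi-projective variety $Y$, embedded in $\xX$ as a closed analytic subset;
\item some ample class on $Y$ extends to $H^2(\xX,\bZ)$;
\item $M$ is as in Proposition-Definition~\ref{DT class}(1).
\end{enumerate}
Its invariants are
$$\GW_\Gamma(\eta)=\la a,G_\Gamma\ra,\qquad \DT(\eta)=\la a,\ p_*(c_2(R\pi_*\bF)\cap[M]^\vir)\ra.$$
\end{setup}

As $R\pi_*\bF$ has rank one, its second Chern class does not depend on the choice of $\bF$. Only finitely many $\GW_\Gamma(\eta)$ are non-zero, because $\|z\|$ is bounded on compact sets.

\subsection{Reduced classes}
Let $(X,\sigma)$ be a quasi-projective holomorphic symplectic fourfold. A \emph{twistor family} is a deformation $(\xX,\sigma_t)$ over a disc such that, for every effective class $\beta$ on $X$, the period $\int_\beta\sigma_t$ has a simple zero at $t=0$ and no other zero. The volume form is $\sigma_t^2$. For projective $X$, the usual twistor family of a K\"ahler class is an example. So is the family of twisted cotangent bundles of $\bP^2$. The same constructions for a K3 surface or for $T^*\bP^1$ give examples after taking the product with $\bC^2$.

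\begin{prop}\label{twistor}
Let $Z$ consist of the connected cycles of class $\beta$ in a twistor family.
\begin{enumerate}
\item The one-vertex classes $G_\Gamma$ are given by the reduced Gromov-Witten classes of $X$. We have $G_\Gamma=0$ if $\Gamma=\Gamma_7(k)$ or if $\Gamma$ has more than one vertex.
\item $M=M_\beta$. If $X$ is projective, $[M]^\vir$ is the reduced class $[M_\beta]^\red$ of \cite{KiP,COT}, for a suitable orientation, which we call canonical.
\end{enumerate}
\end{prop}

\begin{proof}
The period vanishes scheme-theoretically on the moduli spaces \cite{MP,BuF}, so they lie over $t=0$. Each relative cone is then the product of the absolute cone with the line spanned by $\kappa$, the obstruction to deforming along the disc. For stable maps this gives the reduced class \cite{MP}. With several vertices, the fiber product over the disc is a Gysin pullback along a diagonal, applied to a class supported over the origin. It vanishes because the normal bundle of the diagonal is trivial. Also $c_3=0$, since $T\cong T^\vee$.

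For sheaves, $\kappa$ is isotropic. Together with the obstruction class of the Poisson structure $\sigma^{-1}$ it spans a trivial non-degenerate plane $P$ \cite[Proposition~2.9]{CMT}. The cosections dual to $P$ confine the absolute cone to $P^\perp$, and $[M_\beta]^\red$ is the class of this cone in $P^\perp$ \cite{KiP}. The line $\bC\kappa$ projects isomorphically onto $P^+$. If we orient $P$ by this isomorphism, the two classes agree.
\end{proof}

\section{Regular Families}

In this section and the next we fix $d$ and assume that $\|z\|\leq d$ on $Z$. The normal bundle $N$ of a nodal curve $C$ in a fiber has rank three and determinant $\omega_C$.

\begin{defi}\label{types}
A cycle is \emph{ordinary} if its support is one of the following:
\begin{enumerate}
\item[(a)] a smooth rational curve, or two such curves meeting at one node, with $N^\vee$ globally generated;
\item[(b)] a smooth genus one curve with $N$ semistable and having no Jordan-H\"older factor of finite order $m$, $2\leq m\leq d$.
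\end{enumerate}
It is \emph{special} if its support is one of the following:
\begin{enumerate}
\item a nodal chain of three smooth rational curves;
\item smooth curves of genus one and zero meeting at one node;
\item a smooth genus two curve;
\item a smooth genus one curve with $N$ a sum of three distinct degree zero line bundles, exactly one of which has finite order $m$ with $2\leq m\leq d$;
\item an irreducible rational curve with one node.
\end{enumerate}
The \emph{type} $\tau$ of a special cycle records the case, the multiplicities and, in case (4), the number $m$. We write $Z_\tau$ for the stratum of type $\tau$, $Z^\spl$ for the union of these strata and $U$ for the set of ordinary cycles.
\end{defi}

A special cycle in the closure of $Z_\tau$ either has type $\tau$ or has larger index.

\begin{defi}
A family is \emph{regular} if:
\begin{enumerate}
\item[(R1)] the cycles which are neither ordinary nor special lie in a closed analytic subset of dimension at most $b-2$;
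\item[(R2)] for the support $C$ of any ordinary or special cycle, the tangent space of $B$ surjects onto the obstruction space $H^1(T|_C/T_C)$ of equisingular deformations, and in case (4) the torsion condition is cut out transversely.
\end{enumerate}
A \emph{regular system} over a nodal curve $A$ is a family $\xX\to B$ with a submersion $B\to A$ of relative dimension $b$, such that every fiber is a regular family and $Z=U\sqcup Z^\spl$.
\end{defi}

In a regular family each $Z_\tau$ is a manifold of dimension $b-1$.

\subsection{Generic regluing}
The next construction is Pardon's regluing \cite{Par} for volume-preserving maps; compare \cite{KT}. We give the proof because we also need to control normal bundles.

Let $K\subset Z$ be compact, $V\subset\xX$ a Stein open set and $D\subset V$ an effective divisor. Assume that $D$ meets the union of the supports of the cycles in $K$ in a compact set, and that it meets each of their components in a non-empty finite set. Let $\rho$ be the norm of an equation of $D$. For small $\epsilon$, a neighbourhood of the supports is the union of an inner piece $\{\rho<2\epsilon\}$ and an outer piece, the complement of $\{\rho\leq\epsilon\}$. Glue the two pieces by a volume-preserving map $\phi$ over $B$ which is close to the identity. After shrinking, we get a family $\xX_\phi$ which still contains $D$.

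\begin{prop}\label{regluing}
Let $g$ be a holomorphic function on $B$. There are maps $\phi$, arbitrarily close to the identity and equal to it over $\{g=0\}$, such that $\xX_\phi$ is regular near $K$ over $\{g\neq0\}$. We may also assume there that a general smooth rational curve has $N=\oO\oplus\oO(-1)^2$.
\end{prop}

\begin{proof}
A relative $2$-form $\xi$ on $V$ with poles along $D$ defines a divergence-free vector field $v$ by $v\lrcorner\,\Omega=d\xi$. We vary $\phi$ by composing it with the flow of $gv$. Let $C$ be the support of a cycle near $K$ with $g\neq0$. The first-order effect on $C$ and on its normal bundle depends only on a finite jet of $\xi$ at $C\cap D$, once the pole order is fixed. Such jets can be prescribed freely, since $V$ is Stein. Since $D$ is ample on $C$, principal parts at $C\cap D$ span $H^1$ of any vector bundle on $C$.

If $h$ vanishes on $C$, then $d(h\xi)|_C=dh\wedge\xi$. At smooth points of $C$ we have $N^\vee\wedge\Omega^2=\Omega^3$. So we obtain all meromorphic sections of $T|_C$ near $C\cap D$, and the variations span $H^1(T|_C)$. They then also span $H^1(C',f^*T)$ for every finite birational map $f\colon C'\to C$.

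If $h_1$ and $h_2$ vanish on $C$, the field defined by $h_1h_2\xi$ vanishes on $C$. Its normal derivative is a traceless endomorphism of $N$. Up to a twist, $\End_0N$ is the kernel of $N^\vee\otimes\Lambda^2N^\vee\to\Lambda^3N^\vee$, and the endomorphisms obtained are the tensors
$$dh_1\otimes(dh_2\wedge\nu)+dh_2\otimes(dh_1\wedge\nu),\qquad \nu\in N^\vee.$$
These span the kernel. Hence, for nodal $C$, the variations which keep $C$ span $H^1(\End_0N)$.

Thus, near any pair $(\phi,f)$, finitely many of these parameters make the space of maps unobstructed and the classifying map of $N$ submersive. By Sard's theorem and second countability, the $\phi$ which are transverse for any given countable collection of conditions on $f$ and $N$ form a residual set. Choose $\phi$ in such a set. This gives (R2) and the last assertion, and it remains to count dimensions.

Birational maps from curves $C'$ in an $e$-dimensional equisingular family now form a space of dimension $b+e+4\chi(\oO_{C'})$. For the normalization of a curve with $r$ components this is $b+\sum(1-g_i)$. Gluing two smooth points lowers the dimension by $2$. Gluing a point to a node, or killing a tangent vector at a smooth point or a node, lowers it by at least $3$. Connecting the components takes $r-1$ gluings and leaves dimension at most $b+2-r-\sum g_i$. If the resulting map is not an embedding, one more such condition holds. So outside dimension $b-2$ the support is one of the curves in Definition~\ref{types}.

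Finally, $N^\vee$ fails to be globally generated in codimension $3$ on $\bP^1$, and in codimension $2$ on a union of two rational curves. In genus one, instability has codimension at least $3$. Among semistable bundles a torsion factor is a codimension one condition, and a repeated factor or a second torsion factor is one more. All these loci are analytically constructible, so (R1) follows.
\end{proof}

To apply this to a whole counting problem at once, we use Jouanolou's affine bundle. This keeps the family holomorphic, and it also gives the resolutions needed in Proposition-Definition~\ref{DT class}.

\begin{prop}\label{replacement}
Any counting problem can be replaced by a triple $(\xX\to B,Z,a)$ in which the family satisfies the conclusions of Proposition~\ref{regluing} and condition (2) of Proposition-Definition~\ref{DT class}. This does not change the pairing of $a$ with the pushforward of any virtual class of stable maps or sheaves, with or without the insertions above.
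\end{prop}

\begin{proof}
Choose an affine space bundle $\widetilde Z\to Z$ with $\widetilde Z$ affine, a closed embedding $\widetilde Z\subset\bC^n$, and a continuous section $s$. Pass to $\xX\times\bC^n\to B\times\bC^n$, whose cycle space $Z\times\bC^n$ contains $\widetilde Z$ as a graph. Multiply $a$ by the pullback of the generator of $H_c^{2n}(\bC^n)$ under $(z,x)\mapsto x-s(z)$. The pairings are unchanged. The new class can be supported arbitrarily close to the intersection $\widetilde Z_0$ of $\widetilde Z$ with a large open ball.

A general divisor $D_Y\subset Y$ in a high multiple of the ample class contains no component of a cycle in $Z$. The set
$$\{(x,\tilde z): x\in D_Y\cap\operatorname{supp}z\}\subset\xX\times\bC^n$$
is finite over $\widetilde Z$. It is therefore Stein and has a Stein neighbourhood $V$ \cite{Siu}. By Setup~\ref{counting problem}(2) and the Oka principle, $\oO(D_Y)$ extends from $V\cap(Y\times\bC^n)$ to $V$. Its section extends by Cartan's Theorem B and defines a divisor $D$.

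Multiply the base by a disc with coordinate $t$. Apply Proposition~\ref{regluing} with $g=t$ and with $K$ the closure of $\widetilde Z_0$ in $\{t=0\}$. By \cite{Siu}, $\widetilde Z_0$ has a Stein neighbourhood in the new cycle space, and $\oO(D)$ is positive on the cycles in it. A compactly supported class on the fiber $t=0$ extends to nearby fibers, and its pairings are constant by base change. By Sard's theorem, a general nearby fiber has the required properties.
\end{proof}

\subsection{Connecting special cycles}

\begin{prop}\label{link}
Let $z_0,z_1$ be special cycles of the same type $\tau$ in two regular families with bases of dimension $b$. After moving $z_0$ and $z_1$ slightly in their strata, there is a regular system over a connected smooth curve, with two points $0$ and $1$, such that:
\begin{enumerate}
\item the fiber over $i$ is a neighbourhood of the support of $z_i$ in the $i$-th family;
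\item $z_0$ and $z_1$ lie in the same connected component of $Z_\tau$;
\item the total space has a line bundle which is positive on all components of the cycles.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C_i$ be the support of $z_i$, and choose a smooth point on each of its components. These pointed curves lie in an equisingular holomorphic family $C_s$ over a disc. Let $C_s^\circ$ be the complement of the nodes and the chosen points. The union of the $C_s^\circ$ is Stein and has the homotopy type of a graph, so vector bundles on it are trivial. Choose a nowhere vanishing $1$-form $\vartheta_s$ on $C_s^\circ$ and a coordinate $u$ at each puncture.

By the tubular neighbourhood theorem for Stein submanifolds, the $i$-th family is glued near $C_i$ from standard pieces, each multiplied by a ball in $\bC^b$. One piece is a neighbourhood of the zero section in $C_i^\circ\times\bC^3$. The others are polydiscs in $\bC^4$, in which $C_i$ is one or two coordinate axes. We may assume that the volume forms are $\vartheta_i\wedge dx_1\wedge dx_2\wedge dx_3$ and the standard form, because a factor $h$ is absorbed by the substitution
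\begin{equation}\label{absorb}
x_3\longmapsto\int_0^{x_3}h\,dx_3.
\end{equation}
The gluing maps are defined near circles $|u|=\epsilon$ and have the form
$$\phi_i(u,x,y)=(u,\ell_i(u)x)+r_i(u,x,y),\qquad y\in\bC^b.$$
Here $\ell_i$ is a loop in $GL_3$ with determinant $\pm\vartheta_i/du$. The remainder $r_i$ vanishes at $x=y=0$, and so does the $x$-derivative of its last three components.

The loops $\ell_0,\ell_1$ have the same winding number, so they lie in a holomorphic family $\ell_s$. In case (4) we make this choice more carefully. As the modular curve $Y_1(m)$ is irreducible, there is a family of pairs $(C_s,N_s)$ of type $\tau$ joining the given pairs. We take $\ell_s$ to be transition functions of $N_s$ with determinant $\pm\vartheta_s/du$, and choose the coordinates above to match.

Put $\phi_s=(u,\ell_sx)+(1-s)r_0+sr_1$. This is biholomorphic near the circle. Correct it by \eqref{absorb} so that it preserves the volume forms. The correction does not change $\phi_0$ or $\phi_1$, and in case (4) it does not change $\ell_s$. We obtain a family with the given ends which contains the cycles of type $\tau$ supported on $C_s$. Condition (R2) for the fiber at $C_s$ fails only for a discrete set of $s$, so it holds along an arc from $0$ to $1$.

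Apply Proposition~\ref{regluing} to this arc, with $g=s(1-s)$ and with $D=\{u=0\}$ in the polydiscs around the chosen points. The arc persists by transversality, and $\oO(D)$ gives (3). The closure of the set of cycles which are neither ordinary nor special has dimension at most $b-1$. It meets the fibers over $0$ and $1$ in dimension at most $b-2$, since these fibers are regular. Remove it. The remaining cycles at which a fiber fails (R2) form a constructible set lying over countably many values $s\neq0,1$. After shrinking $Z$ there are finitely many such values, and we remove those fibers. The component of the $b$-dimensional manifold $Z_\tau$ containing the arc stays connected.
\end{proof}

\section{Comparison of Sheaves and Stable Maps}

\subsection{Ordinary cycles}
We first show that ordinary cycles do not contribute on the sheaf side.

\begin{lem}\label{BN}
Let $F$ be stable. If $\chi(\oO_W)\geq0$ for every subscheme $W$ of its scheme-theoretic support, then $H^1(F)=0$. This holds when the cycle of $F$ is ordinary.
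\end{lem}

\begin{proof}
If $H^1(F)\neq0$, the dual sheaf $\mathcal Ext^3(F,\oO)$ has a non-zero section, which generates a subsheaf $\oO_W$. By stability, every non-zero subsheaf of the dual has $\chi<0$. This proves the first claim. For the second, $\oO_W$ is filtered by quotients of the bundles $\operatorname{Sym}^jN^\vee$. In case (a) these quotients have $H^1=0$. In case (b) they are quotients of semistable bundles of degree zero. In both cases they have $\chi\geq0$.
\end{proof}

The Thom-Porteous construction \cite[\S14.4]{Ful} localizes $c_2(R\pi_*\bF)$ to the locus $H^1(F)\neq0$, compatibly with pullback. So $p_*(c_2(R\pi_*\bF)\cap[M]^\vir)$ has a canonical lift to the complement of $U$.

On the Gromov-Witten side we use the following rigidity property.

\begin{lem}\label{rigid}
Let $C$ be the support of an ordinary cycle. Let $f\colon C'\to C$ be a surjection from a connected nodal curve, of degree at most $d$ over each component. Then every deformation of $f$ in $\xX$ factors through a unique deformation of $C$.
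\end{lem}

\begin{proof}
Put $\qQ=f_*\oO_{C'}/\oO_C$. We claim that $H^0(N\otimes\qQ)=0$. In case (a), $H^0(\qQ)=0$ because $H^1(\oO_C)=0$, and $N$ is a subbundle of a trivial bundle. In case (b), the trace splits $f_*\oO_{C'}=\oO_C\oplus\qQ$, so again $H^0(\qQ)=0$. If a non-trivial factor $L$ of $N$ had $H^0(L\otimes\qQ)\neq0$, then $f^*L$ would be trivial. Taking norms, so would $L^{\deg f}$, which is excluded. This proves the claim.

Now argue by induction over small extensions of Artinian rings. The local lifts of the deformation of $C$ form an $N$-torsor. Pulling back the ideal of a local lift by the deformed map gives a section of $N\otimes f_*\oO_{C'}$, and changing the lift by a section of $N$ changes it by that section. We get a global section of $N\otimes\qQ$, which is zero. So locally there is exactly one lift through which the map factors, and these lifts glue.
\end{proof}

The supports of cycles converging to an ordinary cycle are images of stable maps which subconverge to such a map $f$. So $U$ is open, and it is the disjoint union of the following manifolds:
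\begin{itemize}
\item $S^0_k$, the cycles $kC$ with $C$ as in (a), of dimension $b+1$;
\item $S_{k,l}$ for $k<l$, the cycles $kC_1+lC_2$ with $C_1\cup C_2$ as in (a), of dimension $b$;
\item $S^1_k$, the cycles $kC$ with $C$ as in (b), of dimension $b$.
\end{itemize}
Write $S_{k,k}\subset S^0_k$ for the divisor of reducible curves.

\subsection{Stable maps in regular systems}
In this subsection we work in a regular system over $A$. Homology and dimensions are taken relative to $A$.

Call the following diagrams \emph{basic}, and assign to each a \emph{home}:
\begin{itemize}
\item $\Gamma_3(k),\Gamma_5(k),\Gamma_6(k),\Gamma_7(k)$, with home $S^0_k$;
\item the diagrams with exactly two vertices, both of genus zero, of weights $k,l$, with home $S_{k,l}$;
\item $\Gamma_2(k)$, with home $S^1_k$.
\end{itemize}
The home of $\Gamma$ is open and closed in $U_{\geq\iota(\Gamma)}$. Let $h_\Gamma$ be the restriction of $G_\Gamma$ to it. Only maps of degree one occur there. So $h_\Gamma$ is the insertion of $\Gamma$, integrated along the universal curve and capped with the fundamental class.

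\begin{prop}\label{ordinary contribution}
For any diagram $\Gamma$, the restriction of $G_\Gamma$ to $U_{\geq\iota(\Gamma)}$ is a linear combination of the classes $h_{\Gamma'}$ with $\iota(\Gamma')\geq\iota(\Gamma)$. The coefficients do not depend on the system. If $\Gamma$ is basic, the combination is $h_\Gamma$ plus terms of larger index.
\end{prop}

\begin{proof}
Fix the multiplicities of the cycle. Let $S$ be the space of deformations of its support $C$, and let $\fM$ be the stack of rational curves with at most one node, or of smooth genus one curves. Let $\Cov\to\fM$ be the proper stack of stable surjections $f\colon C'\to C$ of shape $\Gamma$ which give these multiplicities. By Lemma~\ref{rigid}, the corresponding part of $M_\Gamma$ is $\Cov\times_\fM S$. Let $\fB\to\fM$ be the stack of rank three bundles $N$ with $\det N\cong\omega_C$. We first show that $G_\Gamma$ is pulled back from a class on $\fB$.

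In genus one, $\Cov\to\fM$ has a relative virtual class. The virtual class of $M_\Gamma$ is its pullback to $S$, multiplied by the Euler class of the bundle $H^1(f^*N)/H^1(N)$. This Euler class is a Chern class of $R\Gamma(N)-R\Gamma(f^*N)$, which is defined over all of $\fB$.

In genus zero, (R2) says that $S\to\fM\times A$ is smooth. So the normal cone of $M_\Gamma$ over $\fM_\Gamma\times A$ is a smooth pullback of the normal cone $\mathfrak c$ of $\Cov\to\fM_\Gamma$. Put $W=T|_C$. After dividing by the relative tangent bundle of $S\to\fM\times A$, the dual obstruction theory becomes
$$\operatorname{Cone}\big(R\Gamma(C,W)\to R\Gamma(C',f^*W)\big).$$
The tangent complex of $\Cov\to\fM_\Gamma$ is computed by the same expression with $R\mathcal Hom(\Omega_C,\oO_C)$ in place of $W$. The embedding of $\mathfrak c$ is therefore induced by $W^\vee\to\Omega_C$. Hence the cone, its embedding and the insertions all come from the stack $\fN$ of surjections $W^\vee\to\Omega_C$ with $\det W$ trivialized and kernel $N^\vee$ as in (a). Intersecting with the zero section and pushing forward gives an algebraic cycle class on $\fN$ whose pullback is $G_\Gamma$. Now $\fN$ is open in the vector bundle stack over $\fB$ of extensions of $\Omega_C$ by $N^\vee$. So this class comes from $\fB$. If $\Cov$ lies over the reducible curves, the same argument gives a class on that divisor.

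It remains to compute the cohomology of $\fB$ in low degrees. The fiber over $C$ has the homotopy type of $\operatorname{Map}(C,BSU(3))$, and its cohomology is freely generated by the K\"unneth components of $c_2(N)$ and $c_3(N)$ \cite{AB}. These can be rewritten in terms of $c_2$, $c_3$ and $\psi$ classes. Write $\varpi$ for the universal curve. The Leray spectral sequence gives the following.
\begin{itemize}
\item For smooth rational curves the base is $BPGL_2$, and $H^4$ is spanned by $(\varpi_*c_2)^2$, $\varpi_*(\psi c_2)$, $\varpi_*\psi^3$ and $\varpi_*c_3$.
\item For two ordered rational components, $H^2$ is spanned by the two $\psi$ classes at the node and the integrals of $c_2$ over the components.
\item In genus one the base has no rational $H^2$, and $H^2$ is spanned by $\varpi_*c_2$.
\end{itemize}
These are exactly the basic insertions. With the Gysin sequence of the divisor of reducible curves, this proves the first two claims. For the last, the only stratum of $U$ of index $\iota(\Gamma)$ that meets the image of $M_\Gamma$ lies in the home of $\Gamma$.
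\end{proof}

\begin{prop}\label{detect}
For each special type $\tau$ there is a linear combination $G_\tau$ of the $G_\Gamma$ with the following property. In every regular system, $G_\tau$ is the pushforward of a class $m_\tau\in H_{2b-2}(Z^\spl)$ whose restriction to the special cycles of index at most $\iota(\tau)$ is $[Z_\tau]$.
\end{prop}

\begin{proof}
Put $\iota=\iota(\tau)$, and let $O$ be the complement of the special cycles of index greater than $\iota$. It is enough to find $G_\tau$ restricting to $[Z_\tau]$ on $O$. Indeed, $G_\tau$ then vanishes on $U$ and lifts to $Z^\spl$. On $O\cap Z^\spl$ the lift differs from $[Z_\tau]$ by the boundary of a class on $U$, and we subtract the boundary of that class in $Z^\spl$.

There are finitely many indices. So by Proposition~\ref{ordinary contribution} and induction, each $h_\Gamma$ is the restriction to $U_{\geq\iota(\Gamma)}$ of $G_\Gamma$ plus basic classes of larger index. We use this to cancel contributions on $U$. All diagrams below have index at least $\iota$, so we can work on $O_{\geq\iota}$.

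\emph{Cases (1), (2) and (3).} Here $O_{\geq\iota}$ is the disjoint union of two open sets: the cycles of index $\iota$, and $U_{\geq\iota}$. Take the diagram $\Gamma$ with the shape and weights of $\tau$. Over the cycles of index $\iota$, the space $M_\Gamma$ consists of embeddings of curves of type $\tau$, and it is smooth of the expected dimension. So $G_\Gamma$ is $|\mathrm{Aut}\,\Gamma|\cdot[Z_\tau]$ there. Cancel its restriction to $U_{\geq\iota}$ by basic diagrams, which have index greater than $\iota$, and divide by $|\mathrm{Aut}\,\Gamma|$.

\emph{Case (4), with multiplicity $k$.} The cycles of index $\iota$ form a manifold of smooth genus one curves, open and closed in $O_{\geq\iota}$. In it, $Z_\tau$ is the transverse pullback of a divisor in $\fB$. The class of this divisor is a multiple of $\varpi_*c_2$. Take the same multiple of $G_{\Gamma_2(k)}$ and cancel its terms of larger index on $U$.

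\emph{Case (5), with multiplicity $k$.} The set $S=S^0_k\cup Z_\tau$ is open and closed in $O_{\geq\iota}$. It is parameterized by a manifold of immersions $C\to\xX$, with $C$ a rational tree having at most one node. Take the loop diagram $\Gamma=\Gamma_4(k)$. Over $S$, the space $M_\Gamma$ has two disjoint parts. In the first, the two ends of the loop are the two preimages of the double point. This part contributes $2[Z_\tau]$. In the second they have the same image in $C$, and this part is $\Cov\times_\fM S$. The covers have degree one, so $\qQ=0$. The proofs of Lemma~\ref{rigid} and Proposition~\ref{ordinary contribution} then apply to immersions, with no condition on $N$. So the second part contributes one fixed combination of basic classes over the whole of $S$. Cancel it, cancel the contributions on the rest of $U$, and divide by $2$.
\end{proof}

\subsection{The universal formula}

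\begin{thm}\label{universal formula}
There are rational numbers $c_\Gamma$ such that every counting problem $\eta$ satisfies
$$\DT(\eta)=\sum_\Gamma c_\Gamma\GW_\Gamma(\eta).$$
\end{thm}

\begin{proof}
Counting problems can be rescaled, and added by disjoint union. To make the dimensions of the bases agree, multiply $B$ by $\bC^n$ and $a$ by the generator of $H^{2n}_c(\bC^n)$. By linear algebra it is then enough to show that $\DT(\eta)=0$ whenever all $\GW_\Gamma(\eta)$ vanish.

By Proposition~\ref{replacement} we may assume that the family is regular. Removing an analytic subset of dimension at most $b-2$ changes neither $H_{2b-2}(Z)$ nor $H_c^{2b-2}(Z)$. So we may assume that $Z=U\sqcup Z^\spl$. The classes $m_\tau$ are not unique, and their coefficients need not agree on different components of a stratum. We deal with this by joining the components inside one larger system.

\emph{Step 1: construction of the system.} Start with the constant system over a disc with center $o$. A \emph{sheet} is a connected component of a special stratum over one irreducible component of $A$. Mark the finitely many sheets whose closures meet the support of $a$ in the fiber over $o$.

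Go through the types in decreasing order of index. If there are marked sheets of type $\tau$, choose one as the reference sheet, and join each of the others to it as follows. Take general points $z_0,z_1$ of the two sheets, over distinct smooth points $p_0,p_1\neq o$ of $A$. Take the system given by Proposition~\ref{link}. Delete closed subsets of the fibers over $p_0,p_1$, so that they agree with its two ends, and glue it in along these fibers. The result is a regular system over a curve with one more component and two more nodes. The old sheets stay connected, and the fiber over $o$ is unchanged.

Over the new component, $z_0$ and $z_1$ lie on one sheet of type $\tau$, which we call the connecting sheet. Finitely many other sheets over this component contain $z_0$ or $z_1$ in their closure. They have smaller index, and we mark them. As there are finitely many types, the process ends.

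\emph{Step 2: multiplicities.} Consider collections of $b$-dimensional analytic $\bQ$-cycles on $Z^\spl$, one over each component of $A$, which have the same restriction to the fiber at each node. Such a collection assigns a coefficient to every sheet. Each class $m_\tau$ gives a collection by base change.

The sheaf theory gives one too. Over each component of $A$, Proposition-Definition~\ref{DT class}(2) applies on small Stein open sets of cycles. By Lemma~\ref{BN}, the localized class of $c_2(R\pi_*\bF)\cap[M]^\vir$ pushes forward to a top-dimensional class on $Z^\spl$. These local cycles glue, and they agree at the nodes by base change. Call the resulting collection $m_{\DT}$.

By the triangularity in Proposition~\ref{detect}, we can choose numbers $\lambda_\tau$ such that
$$m=m_{\DT}-\sum_\tau\lambda_\tau m_\tau$$
has coefficient zero on every reference sheet. We claim that $m$ vanishes on every marked sheet, and argue by increasing induction on the index. Consider the multiplicity of the restriction of $m$ to the fiber at a gluing point $z_i$. Computed on the old component, it is the coefficient of the given sheet, because $z_i$ is general there. Computed on the new component, it is the coefficient of the connecting sheet plus a combination of coefficients of marked sheets of smaller index. The latter vanish by induction. So the two joined sheets have equal coefficients, and the claim follows.

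The restriction of $m$ to the fiber over $o$ is thus disjoint from the support of $a$. Therefore $\DT(\eta)=\sum\lambda_\tau\la a,G_\tau\ra=0$.
\end{proof}

\section{Local Calculations}

Write $c(k)\in\bQ^6$ for the coefficients of $\Gamma_1(k),\dots,\Gamma_6(k)$ in Theorem~\ref{universal formula}. In each example below, curve classes are indexed by a degree $n\geq1$, and all other diagrams contribute zero. This is either by Proposition~\ref{twistor} or because there are no rational curves. Let $v(n)\in\bQ^6$ be the vector of the six Gromov-Witten invariants in degree $n$. Then
\begin{equation}\label{convolution}
\DT(n)=\sum_{k|n}c(k)\cdot v(n/k).
\end{equation}

We allow equivariant examples, by a device from \cite{Par}. Let $\bC^*$ act on $\xX$ over $B$, preserving $\Omega$ and with compact fixed locus in $Z$. Let $t$ be the equivariant parameter. By localization, every large power $t^j$ is the image of a compactly supported equivariant class $a$ on $Z$. The Borel construction gives a counting problem over $B\times\bP^m$. If an equivariant class $\gamma$ has complex dimension $e$ and $m=j-e$, its pairing with $a$ is $\int_{\bP^m}t^j\int\gamma$. This is the localized integral $\int\gamma$ evaluated at $t=1$. So \eqref{convolution} holds for localized equivariant invariants, for all integer weights with compact fixed locus.

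\subsection{The orientation on a product}
Let $S$ be a symplectic surface, and let $t_1,t_2$ be the weights on $\bC^2$. Stable sheaves on $S\times\bC^2$ lie on fibers, so $M=M_S\times\bC^2$ is smooth. The obstruction bundle is
$$\Ext^2_S(F,F)\oplus(T_{M_S}\otimes\bC^2)\oplus(\Hom(F,F)\otimes\Lambda^2\bC^2).$$
It has the maximal isotropic subbundle $\Lambda=\Ext^2_S(F,F)\oplus(T_{M_S}\otimes\bC_{t_1})$. So the virtual class is $s\cdot e(\Lambda)$ for a sign $s$. In a twistor family $\kappa$ spans $\Ext^2_S(F,F)$, and the class is $s\cdot e(T_{M_S}\otimes\bC_{t_1})$ (cf. \cite{COT}).

\begin{lem}\label{sign}
We have $s=1$ on any component of $M_S$ which contains a line bundle on a smooth curve of genus $g\geq2$.
\end{lem}

\begin{proof}
By Theorem~\ref{orientations}, $s$ is constant in families of pairs $(S,F)$. Deformation to the normal cone replaces $S$ by the cotangent bundle of the curve. So $s$ depends only on $g$.

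Take a K3 surface $S$ with an irreducible class of square $2g-2$, and the twistor family of $S\times\bC^2$. Apply Proposition~\ref{replacement} to compare the integrals of $1$ over $M$ and over the space of genus zero stable maps. All cycles have $\|z\|=1$. Both pushforwards have the top dimension $b+1$, so they are determined at smooth rational curves with $N=\oO\oplus\oO(-1)^2$. Both have multiplicity one there, by our normalization and deformation to the normal cone. Hence $s\cdot e(M_S)$ is the reduced genus zero invariant of $S$. By the Yau-Zaslow formula \cite{BL}, that invariant is $e(M_S)>0$.
\end{proof}

\subsection{A genus two curve}

\begin{prop}\label{genus two}
The first entry of $c(n)$ is $\mu(n)n^3$.
\end{prop}

\begin{proof}
Take $B$ a point and $\xX=T^*C\times\bC^2$, with $C$ of genus two and with non-zero weights $\hbar+t_1+t_2=0$ on the fibers over $C$. The only non-constant stable maps of genus at most two are sections over $C$. So $v(n)=0$ for $n>1$, and the only non-zero entry of $v(1)$ is
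$$\la\,\ra_{2,1}=e(-R\Gamma(C,N))=t_1t_2/\hbar.$$

In degree $n$, $M_S$ is the moduli space of Higgs bundles of rank $n$ and degree $n+1$. It is connected and contains line bundles on smooth spectral curves, so Lemma~\ref{sign} applies. It has an \'etale cover $T^*J\times\check M$ of degree $n^4$, where $J$ is the Jacobian and $\check M$ parameterizes traceless Higgs bundles with fixed determinant. On $J$ we have $\ch(R\pi_*\bF)=1-n\theta$, with $\theta$ the theta divisor. So $\int_Jc_2(R\pi_*\bF)=n^2$. The tangent weights of $T^*J$ are $0,0,\hbar,\hbar$, and $\Ext^2_S(F,F)$ has weight $\hbar$. Therefore
$$\DT(n)=\frac{\hbar}{t_1t_2}\cdot\frac{t_1^2t_2^2}{\hbar^2}\cdot\frac{n^2}{n^4}\cdot I_n,\qquad I_n=\int_{\check M}e(T_{\check M}\otimes\bC_{t_1}).$$
By \eqref{convolution}, the first entry of $c(n)$ is $I_n/n^2$ for every choice of weights. Now $I_n$ is a polynomial in $t_1/\hbar$, so it is constant. Its value at $t_1=0$ is $e(\check M)$. By non-abelian Hodge theory, $\check M$ is homeomorphic to the twisted $SL_n$ character variety. In genus $g\geq2$ this has Euler characteristic $\mu(n)n^{4g-3}$, by a theorem of Mereb \cite[Corollary~5.8.1]{Mer} building on \cite{HRV}. So $I_n=\mu(n)n^5$.
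\end{proof}

\subsection{A family of local elliptic curves}
Let $E$ be an elliptic curve, $B$ its dual and $\pP$ the Poincar\'e bundle. Let $\xX$ be the total space of $N=\pP\oplus\pP^{-1}\oplus\oO$ over $E\times B$, with non-zero weights $t_1+t_2+t_3=0$.

\begin{prop}\label{elliptic}
Here $\DT(n)=0$ and $v(n)=(-\tfrac1{12}\sigma_3(n),\,2\sigma_1(n),\,0,0,0,0)$.
\end{prop}

\begin{proof}
A stable sheaf is a bundle on $E$ with a Higgs field valued in a sum of degree zero line bundles. The field preserves the Harder-Narasimhan filtration. So the bundle is semistable of degree one, it has $H^1=0$, and $\DT(n)=0$.

By virtual localization \cite{GP}, the Gromov-Witten invariants are integrals of $e(-R\Gamma(f^*N))$ over $\overline M_{g,r}(E,n)\times B$. Put $\xi=c_1(\pP)\in H^1(E)\otimes H^1(B)$. By Grothendieck-Riemann-Roch, the integrand is built from tautological classes and insertions of $\xi$. Integration over $B$ selects the terms whose insertions from $E$ have total real degree two. Oberdieck-Pixton \cite{OP} prove that the generating series of genus $g$ Gromov-Witten classes of $E$, with insertions of total real degree $j$, is quasimodular of weight $2g-2+j$. So our genus one and genus two series have weights $2$ and $4$. A quasimodular form of weight $2$ is determined by its coefficient of $q$, and one of weight $4$ by its coefficients of $1$ and $q$.

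We have $\int_{E\times B}c_2=-\int\xi^2=2$. So $\la\tau_0(c_2)\ra_{1,1}=2$, and the genus one invariants are $2\sigma_1(n)$. In genus two and degree one, the moduli space is $E\times\overline M_{1,1}$, and the contracted elliptic tail contributes $-\lambda_1c_2$. This gives $-2/24$. In degree zero the relevant term on $\overline M_2\times E\times B$ is $-\lambda_1\lambda_2c_2$, which gives $-2/5760$. So the genus two series is $-\frac1{12}\big(\frac1{240}+\sum\sigma_3(n)q^n\big)$.
\end{proof}

\subsection{Symplectic surfaces}
Consider the twistor family of $S\times\bC^2$, with weights $t,-t$ on $\bC^2$. By Mumford's relation, a genus $g$ invariant is $(-t^2)^{g-1}$ times the reduced invariant of $S$, with the substitutions $c_2=c_2(S)-t^2$ and $\Delta=-t^2\Delta_S$.

\begin{prop}\label{K3}
Let $S$ be an elliptic K3 surface with $24$ nodal fibers. In $n$ times the fiber class, $\DT(n)=0$ and
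$$v(n)=(0,\,24\sigma_1(n),\,0,\,0,\,-48\sigma_{-3}(n),\,0).$$
\end{prop}

\begin{proof}
The fibers are integral of arithmetic genus one with trivial normal bundle, so Lemma~\ref{BN} gives $\DT(n)=0$. Counting isogenies onto the fiber through a general point gives $\la\tau_0(\mathrm{pt})\ra^S_{1,n}=\sigma_1(n)$. The genus zero invariant is $24\sigma_{-3}(n)$ \cite{KMPS}, and the dilaton equation gives the fifth entry. The fourth is zero because the fiber class has square zero. The others vanish for dimension reasons.
\end{proof}

For $T^*\bP^e$ we compute genus zero descendants as follows. Let $H$ be the hyperplane class. Up to boundary divisors, $n\psi_2=\ev_1^*H-\ev_2^*H$ on the space of two-pointed maps of degree $n$ \cite{LP}. Both sides of each of these boundary divisors have non-zero degree, so they annihilate the reduced class, as in Proposition~\ref{twistor}. The reduced class pushes forward to a multiple $a_n[\bP^e\times\bP^e]$. By the string equation,
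\begin{equation}\label{descendants}
\la\tau_j(\gamma)\ra_{0,n}=\frac{a_n}{n^{j+1}}\int_{\bP^e\times\bP^e}(H_1-H_2)^{j+1}\gamma_2,\qquad \la\Delta\ra_{0,n}=a_n\int_{\bP^e}c_e(\Omega_{\bP^e}).
\end{equation}
These identities also hold equivariantly for a torus preserving the symplectic form.

\begin{prop}\label{A1}
Let $S=T^*\bP^1$, with tangent weights $\pm w$, and put $r=w^2/t^2$. Then $\DT(n)=0$ and
$$v(n)=\Big(0,\,0,\,0,\,-\frac2n,\,-\frac{2(1+r)}{n^3},\,\frac{2r}{n^5}\Big).$$
\end{prop}

\begin{proof}
All cycles are ordinary, so $\DT(n)=0$. The class $c_2=-w^2-t^2$ is constant, so the first three entries vanish for dimension reasons. The reduced genus zero invariant is $n^{-3}$, so $a_n=1/n$. Now use \eqref{descendants} with $\int(H_1-H_2)^2=-2$ and $\int(H_1-H_2)^4=-2w^2$.
\end{proof}

\subsection{The cotangent bundle of the plane}

\begin{prop}\label{plane}
For the twistor family of $T^*\bP^2$, we have $\DT(n)=0$ and
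$$v(n)=(-1)^{n-1}\Big(\frac{n^3}{128},\,-\frac{3n}{8},\,\frac9n,\,\frac3n,\,-\frac3{n^3},\,\frac6{n^5}\Big).$$
\end{prop}

\begin{proof}
Cao-Oberdieck-Toda \cite{COT} compute
\begin{gather*}
\la\tau_0(H^2)\tau_0(H^2)\ra_{0,n}=\frac{(-1)^{n-1}}n,\qquad \la\tau_0(H^2)\ra_{1,n}=\frac{(-1)^{n-1}n}8,\\
\la\,\ra_{2,n}=\frac{(-1)^{n-1}n^3}{128}.
\end{gather*}
With $c_2=-3H^2$ and \eqref{descendants}, this gives $v(n)$.

For the sheaves we compare ranks on torus fixed loci, as Cao does in \cite{Cao}. Global functions act on a stable sheaf by scalars, so the sheaf lies on the zero section. Also $\Hom(F,F\otimes\Omega_{\bP^2})=0$. Thus $M$ is the smooth projective moduli space of sheaves on $\bP^2$. Its virtual class is the Euler class of the real bundle $(\kappa^\perp/\kappa)^+$, where $\kappa^\perp\subset\Ext^2(F,F)$.

Localize for the torus of $\bP^2$, which preserves $\sigma$ and $\kappa$. At a fixed sheaf $F$, let $e_i$ be the dimension of the invariant part of $\Ext^i(F,F)$. The fixed component has real dimension $2e_1$, and the invariant part of our bundle has real rank $e_2-2$. So the component contributes zero unless
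$$2-2e_1+e_2\leq4.$$
The left side is the constant term of the character $\chi(F,F)$. Let $F_x$ be the character of the derived fiber of $F$, as a sheaf on $\bP^2$, at a fixed point $x$. By the Koszul resolution and localization, $\chi(F,F)=\sum_xF_x^\vee F_x$. Its constant term is the sum of the squares of the coefficients of all the $F_x$. For $x$ in the support, $F_x$ is non-zero and its coefficients sum to zero, so it contributes at least $2$.

Hence a contributing sheaf is supported on one line $L$, and $F_x$ is a difference of two monomials at both fixed points of $L$. It is divisible by $1-y_x$, where $y_x$ is the character of a local equation of $L$. So $F_x=u_x(1-y_x^n)$ for a monomial $u_x$. The two $u_x$ agree on the subtorus which fixes $L$ pointwise, so they are the fibers of an equivariant line bundle $\oO(j)$. Therefore
$$1=\chi(F)=\chi(\oO_{nL}(j))=\tfrac12n(2j+3-n),$$
which forces $n\leq2$. So $\DT(n)=0$ for $n\geq3$. For $n\leq2$, Lemma~\ref{BN} applies, because plane curves of degree at most two have $\chi=1$.
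\end{proof}

\section{Application: Genus Two Invariants of Hyperk\"ahler Fourfolds}

\begin{prop}\label{coefficients}
For all $k\geq1$,
$$c(k)=\mu(k)\Big(k^3,\ \frac k{24},\ \frac1{1152k},\ -\frac1{48k},\ \frac1{48k^3},\ \frac1{48k^5}\Big).$$
\end{prop}

\begin{proof}
The first entry is Proposition~\ref{genus two}. Take the five vectors $v(1)$ of Propositions~\ref{elliptic}, \ref{K3}, \ref{A1} (with $r=0$ and $r=1$) and \ref{plane}. Together with $(1,0,0,0,0,0)$ they form a basis of $\bQ^6$. So the equations \eqref{convolution} for these examples determine $c(n)$ by induction on $n$. It remains to check that the stated vectors satisfy them, that is, that each sum is zero.

We have $\sum_{k|n}\mu(k)k^j\sigma_j(n/k)=1$. So the sum is $-\frac1{12}+\frac2{24}=0$ for Proposition~\ref{elliptic}, and $\frac{24}{24}-\frac{48}{48}=0$ for Proposition~\ref{K3}. For Proposition~\ref{A1} it is a multiple of $\sum_{k|n}\mu(k)$, which vanishes for $n>1$. For $n=1$ it is $\frac1{48}(2-2(1+r)+2r)=0$. For Proposition~\ref{plane} it is
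$$\Big(\sum_{k|n}\mu(k)(-1)^{n/k-1}\Big)\cdot\frac{(n^2-1)(n^2-4)(n^4+3n^2+4)}{128\,n^5}.$$
The first factor vanishes for $n\geq3$, and the second for $n=1,2$.
\end{proof}

\begin{thm}\label{main theorem}
Let $X$ be a holomorphic symplectic fourfold and $\beta$ an effective curve class. With the canonical orientation, the number \eqref{main formula} satisfies
$$n_{2,\beta}=\int_{[M_\beta]^\red}c_2(R\pi_*\bF)\in\bZ.$$
\end{thm}

\begin{proof}
Take a twistor family of $X$. Let $Z$ be the projective variety of connected cycles of class $\beta$, and put $Y=X$ and $a=1$. This is a counting problem $\eta$ with $b=1$. By Proposition~\ref{twistor}, $\DT(\eta)$ is the stated integral, and only $\Gamma_1(k),\dots,\Gamma_6(k)$ contribute on the Gromov-Witten side. They give the six reduced invariants in \eqref{main formula}, summed over the classes $\gamma$ with $k\gamma=\beta$. The equality now follows from Theorem~\ref{universal formula} and Proposition~\ref{coefficients}. The number is an integer because both $[M]^\vir$ and $c_2(R\pi_*\bF)$ are integral classes.
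\end{proof}

To compare with \cite{COT}, normalize $\bF$ so that $\det R\pi_*\bF$ is trivial. Then $c_2(R\pi_*\bF)=-\ch_2(R\pi_*\bF)$. By Grothendieck-Riemann-Roch, the theorem reads
$$n_{2,\beta}=-\la\tau_3(1)\ra^{\DT_4}_\beta-\frac1{12}\la\tau_1(c_2)\ra^{\DT_4}_\beta$$
in their notation. For primitive $\beta$, this is the identity they conjectured.

\end{document}
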